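\documentclass[11pt, a4paper]{amsart}
\usepackage[a4paper, margin=3cm]{geometry}
\usepackage{amssymb,amsfonts}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\def\C{\mathbb C}
\def\R{\mathbb R}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks[4]

\begin{document}
\title[On the split property and nuclearity]{On the split property and nuclearity of M\"obius covariant nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

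\begin{abstract}
A local M\"obius covariant net on the circle has the split property if and only if $e^{-sL_0}$ is of trace class for every $s>0$. The modular, Buchholz--Wichmann and conformal nuclearity conditions are equivalent to it as well. Diffeomorphism covariance is not assumed.
\end{abstract}

\maketitle

\section{Introduction}

There are two classical ways of saying that a quantum field theory does not have too many local degrees of freedom. The split property asks for a type $\rm I$ factor between the algebra of a region and that of any slightly larger region. Nuclearity conditions, which go back to Buchholz and Wichmann \cite{BW86}, ask that certain maps defined on the local algebras be nuclear. Buchholz, D'Antoni and Longo showed that nuclearity of the modular map $x\mapsto\Delta^{1/4}x\Omega$ implies the split property, and that the split property implies compactness of this map \cite{BDL90}. The obstacle to a full converse is that the mere existence of a type $\rm I$ factor provides no rate of approximation.

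For M\"obius covariant nets on the circle there is also the trace class condition: $\Tr e^{-sL_0}<\infty$ for all $s>0$, where $L_0$ generates the rotations. It implies the split property \cite{DLR01}. More precisely, it was proved in \cite{BDL07} that
\begin{gather*}
\text{trace class}\ \Leftrightarrow\ L^2\text{-nuclearity}\ \Rightarrow\ \text{modular nuclearity}\\
\Rightarrow\ \text{Buchholz--Wichmann nuclearity}\ \Rightarrow\ \text{conformal nuclearity}.
\end{gather*}
This leaves the problem of reversing the arrows, and above all of deciding whether the split property implies the trace class condition. No argument about a single abstract inclusion can do so, since the operator appearing in $L^2$-nuclearity need not even be compact for a split inclusion \cite{BDL07}.

The best result so far concerns nets that are covariant under all diffeomorphisms. Such nets are split by a theorem of Morinelli, Tanimoto and Weiner \cite{MTW18}, and Henriques and Tener recently proved that they satisfy the trace class condition \cite[Thm. B]{HT26} (see also \cite[Appendix A]{Xu26}). Their proof sews annuli, and annuli act through the Virasoro algebra. A split net need not carry such an action, as the derivatives of the $U(1)$-current show \cite{GLW98, Ko03}. To our knowledge, under M\"obius covariance alone it was not known even whether the split property forces the eigenspaces of $L_0$ to be finite dimensional.

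In this paper we solve the problem for all local M\"obius covariant nets. We prove that the split property and the five conditions displayed above are equivalent. Thus, whether a net is split depends only on its representation of the M\"obius group. We also prove that the net has at least one split inclusion exactly when $\Tr e^{-sL_0}$ is finite for at least one $s$. Together with \cite{MTW18}, the first result contains the trace class theorem of Henriques and Tener.

Our statement is modelled on a theorem of Bikram and Mukherjee \cite[Thm. 4.6]{BM20}. For the algebra of a single generator of a $q$-deformed Araki--Woods algebra, it identifies the quasi-split property with modular nuclearity and with a Hilbert--Schmidt condition. The proofs have a point of resemblance. In theirs, a small gain on one tensor leg is multiplied along all the legs of the Fock space, after which the estimate is read off degree by degree. A general net has no Fock structure, but a chain of type $\rm I$ factors supplies tensor legs. We show that two vectors which factorize at alternating places of the chain are coupled through a product of Hilbert--Schmidt operators, one for each place. Rotating one product vector by the angles $t$ and $-t$ gives such a pair with about $1/\abs{t}$ places. Positivity of $L_0$ passes the average gain to the vacuum, and the divergence of $\int dt/\abs{t}$ makes it as large as we please. To read the estimate degree by degree, we prove that every lowest weight vector of weight $h$ has overlap at least $e^{-\varepsilon h}/40$ with a vector created from the vacuum by a contraction localized in an interval depending only on $\varepsilon$.

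Some of the tools have known antecedents. Holomorphic dependence on $z^{L_0}$ is used in \cite{FJ96, MTW18}, and the split property is combined with averaging over rotations in \cite{HT26}. The determinants by which we measure a bilinear form are the Grothendieck numbers of Banach space theory \cite{Ge90}.

Three sections follow. In \S\ref{Nets} we fix notation and state the results that we quote. In \S\ref{Chains} we prove the estimate for chains of split inclusions, in an abstract setting. In \S\ref{Multiplicities} we bound the multiplicities of $L_0$ and deduce the main result, Thm. \ref{main}.

\section{Nets and Basic Facts}\label{Nets}

Nothing in this section is new. Inner products are linear in the second variable, and inclusions of von Neumann algebras are unital. An \emph{interval} is a nonempty, non-dense, connected open subset $I$ of $S^1$. We write $I'$ for the interior of its complement, and $I\Subset\tilde I$ if the closure of $I$ lies in $\tilde I$.

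\begin{Definition}\label{net}
A \emph{local M\"obius covariant net}, or simply a \emph{net}, consists of von Neumann algebras $\CA(I)\subseteq\mathbf B(\CH)$ indexed by the intervals, a strongly continuous unitary representation $U$ of $PSL(2,\R)$ on $\CH$, and a unit vector $\Omega$, such that:
\begin{enumerate}
\item $\CA(I_1)\subseteq\CA(I_2)$ if $I_1\subseteq I_2$, and $\CA(I_1)$ commutes with $\CA(I_2)$ if $I_1\cap I_2=\emptyset$;
\item $U(g)\CA(I)U(g)^*=\CA(gI)$ for all $g$ and $I$;
\item the generator $L_0$ of the rotations is positive;
\item $\Omega$ spans the space of $U$-invariant vectors and is cyclic for $\bigvee_I\CA(I)$.
\end{enumerate}
\end{Definition}

Put $\omega=\langle\Omega,\cdot\,\Omega\rangle$. We identify $S^1$ with $\R\cup\{\infty\}$ by $e^{i\vartheta}\mapsto\tan(\vartheta/2)$. The rotations then form the stabilizer of the point $i$ of the upper half plane. Let $e^{iaP}$ and $V(\lambda)$ be the unitaries representing $t\mapsto t+a$ and $t\mapsto\lambda t$, $\lambda>0$. The operator $P$ is positive. For $R>0$, put $I_R=(-R,R)$.

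We use the following facts from \cite{BGL93, GF93}. Each $\CA(I)$ is a factor with cyclic and separating vector $\Omega$, and $\CA(I)'=\CA(I')$. Let $S_I=J_I\Delta_I^{1/2}$ be the associated Tomita operator. For $I=(0,\infty)$, where we drop the subscript, one has
\begin{align}\label{BW}
\Delta^{it}=V(e^{-2\pi t}),\qquad JU(g)J=U(\sigma g\sigma),\quad\text{where }\sigma(t)=-t.
\end{align}

An inclusion $B\subseteq M$ is \emph{split} if $B\subseteq F\subseteq M$ for some type $\rm I$ factor $F$. A net has the \emph{split property} if $\CA(I)\subseteq\CA(\tilde I)$ is split whenever $I\Subset\tilde I$. A linear map between Banach spaces is \emph{nuclear} if it can be written as $\sum_n\phi_n(\cdot)\xi_n$, with bounded functionals $\phi_n$ and $\sum_n\norm{\phi_n}\norm{\xi_n}<\infty$. Consider the following maps from $\CA(I)$ to $\CH$:
\begin{align*}
\Phi_{\tilde I,I}(x)=\Delta_{\tilde I}^{1/4}x\Omega,\qquad \Theta_{I,s}(x)=e^{-sP}x\Omega,\qquad \Psi_{I,s}(x)=e^{-sL_0}x\Omega.
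\end{align*}
Here $I\Subset\tilde I$ and $s>0$, and for $\Theta_{I,s}$ the interval $I$ is bounded in $\R$. The net satisfies \emph{modular}, \emph{Buchholz--Wichmann} or \emph{conformal nuclearity} if all maps of the first, second or third kind, respectively, are nuclear.

Every pair $I\Subset\tilde I$ is M\"obius conjugate to a pair $I_R\Subset I_{R'}$, and its \emph{inner distance} is $\ell(\tilde I,I)=\log(R'/R)$. Let $T_{\tilde I,I}$ be the closure of $\Delta_{\tilde I}^{1/4}\Delta_I^{-1/4}$. The net satisfies $L^2$-\emph{nuclearity} if all these operators are of trace class.

\begin{Proposition}[\cite{BDL90, BDL07}]\label{known}
Let $\CA$ be a net, let $I\Subset\tilde I$ and let $\ell=\ell(\tilde I,I)$.
\begin{enumerate}
\item $T_{\tilde I,I}=u\,e^{-\ell L_0}v$ for some unitaries $u$ and $v$.
\item If $\Tr e^{-\ell L_0}<\infty$, then $\Phi_{\tilde I,I}$ is nuclear. If $\Phi_{\tilde I,I}$ is nuclear, then $\CA(I)\subseteq\CA(\tilde I)$ is split.
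\item If $\Tr e^{-sL_0}<\infty$ for all $s>0$, then $\CA$ satisfies Buchholz--Wichmann nuclearity. The latter implies conformal nuclearity.
\end{enumerate}
\end{Proposition}

Next we recall the structure of $U$ (see \cite{FJ96, GLW98}). On $\Omega^\perp$ it is a direct sum of irreducible representations with lowest weights $h\in\{1,2,\dots\}$. In the one of lowest weight $h$, the spectrum of $L_0$ consists of the simple eigenvalues $h,h+1,\dots$. Let $Q_h\subseteq\CH$ be the closed subspace of lowest weight vectors of weight $h$, which may be infinite dimensional. Then $\ker L_0=\C\Omega$ and
\begin{align}\label{character}
\Tr e^{-sL_0}=1+\frac1{1-e^{-s}}\sum_{h\geq1}e^{-sh}\dim Q_h.
\end{align}
The irreducible representation generated by a nonzero $\psi\in Q_h$ can be realized on $L^2(\R_+,dp/p)$ so that $P$ is multiplication by $p$, $(V(\lambda)\xi)(p)=\xi(\lambda p)$, and $\psi$ is a function $c\,p^he^{-p}$. In particular, $V(\lambda)$ converges weakly to the projection onto $\C\Omega$ as $\lambda\to0$ or $\lambda\to\infty$.

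For $\psi\in Q_h$ and $w=a+i\lambda$ with $\lambda>0$, define
\begin{align*}
\psi(w)=\lambda^{-h}e^{iaP}V(\lambda)\psi.
\end{align*}
In the above realization this vector is the function $c\,p^he^{ipw}$. Hence it is holomorphic in $w$, and
\begin{align}\label{coherent}
\psi(i)=\psi,\qquad \norm{\psi(w)}=(\im w)^{-h}\norm\psi,\qquad e^{-sP}\psi(w)=\psi(w+is)\quad(s\geq0).
\end{align}
Moreover, $U(g)\psi(w)=g'(w)^h\psi(gw)$ for all $g\in PSL(2,\R)$. This is clear if $g$ is affine, and also if $w=i$ and $g$ is a rotation. The general case follows from the Iwasawa decomposition and the chain rule.

For $f\in C_c^\infty(\R)$, the boundary value $\psi[f]=\lim_{\lambda\downarrow0}\int f(t)\psi(t+i\lambda)\,dt$ is the function $c\,p^h\hat f(p)$, where $\hat f(p)=\int f(t)e^{ipt}dt$. Taking boundary values in the covariance formula gives
\begin{align}\label{covariance}
U(g)\psi[f]=\psi\big[\big((g')^{h-1}f\big)\circ g^{-1}\big],\quad\text{if $g$ has no pole on the support of $f$.}
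\end{align}
By Eq. \eqref{BW}, $J$ commutes with $L_0$ and permutes the $U$-invariant subspaces, so it preserves $Q_h$. Put $\psi^\dagger=(-1)^hJ\psi\in Q_h$. The next lemma is part of the analysis of Fredenhagen and J\"or\ss\ \cite{FJ96}. We include the proof to make clear that it needs no assumption on multiplicities.

\begin{Lemma}\label{localization}
Let $\psi\in Q_h$, let $K\subseteq\R$ be a bounded interval and let $f\in C_c^\infty(K)$. Then there are $a_n\in\CA(K)$ such that $a_n\Omega\to\psi[f]$ and $a_n^*\Omega\to\psi^\dagger[\bar f]$.
\end{Lemma}

\begin{proof}
Since $\CA(K)\Omega$ is a core for $S_K$, we have to show that $\psi[f]$ lies in the domain of $S_K$ and that $S_K\psi[f]=\psi^\dagger[\bar f]$. Choose $g$ with $gK=(0,\infty)$. Then $S_K=U(g)^*SU(g)$, and the operation on $f$ in Eq. \eqref{covariance} commutes with complex conjugation. So it is enough to prove the same statement for $S$ and $f\in C_c^\infty((0,\infty))$.

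In that case $\hat f$ is entire and decreases rapidly in the closed upper half plane. Therefore $V(\lambda)\psi[f]=c\,(\lambda p)^h\hat f(\lambda p)$ extends to a bounded continuous vector valued function of $\lambda\neq0$, $\im\lambda\geq0$, which is holomorphic in the interior. By Eq. \eqref{BW}, $\psi[f]$ is in the domain of $\Delta^{1/2}$, and $\Delta^{1/2}\psi[f]$ is the value at $\lambda=-1$, namely $(-1)^h\psi[f\circ\sigma]$. Eq. \eqref{BW} also gives $J(\psi(w))=(J\psi)(-\bar w)$. Hence $J\Delta^{1/2}\psi[f]=\psi^\dagger[\bar f]$.
\end{proof}

Finally, we quote the edge-of-the-wedge theorem for distributions, in the case that we need. It is important that the neighborhood does not depend on the functions. Let
\begin{align*}
W_+=\{(z,w)\in\C^2:\im z<0<\im w\},\qquad W_-=\{(z,w)\in\C^2:\im w<0<\im z\}.
\end{align*}

\begin{Proposition}[\cite{Ru71}]\label{edge}
There is an absolute constant $\rho_0>0$ with the following property. Let $G_\pm$ be holomorphic on $W_\pm$, with distributional boundary values on $\R^2$ that agree on $(-1,1)^2$. Then there is a holomorphic function on the polydisc $\{\abs z,\abs w<3\rho_0\}$ that agrees with $G_\pm$ on the intersection of the polydisc with $W_\pm$.
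\end{Proposition}

\section{Chains of Split Inclusions}\label{Chains}

Neither locality nor M\"obius covariance is used in this section. For vectors $u_1,\dots,u_k$ in a Hilbert space, put
\begin{align*}
\vol(u_1,\dots,u_k)=\norm{u_1\wedge\dots\wedge u_k}=\det[\langle u_j,u_l\rangle]^{1/2}.
\end{align*}
The inequalities of Cauchy--Schwarz and Hadamard give
\begin{align}\label{Hadamard}
\abs{\det[\langle u_j,v_l\rangle]}\leq\vol(u_1,\dots,u_k)\prod_l\norm{v_l}\leq\prod_j\norm{u_j}\prod_l\norm{v_l}.
\end{align}
Let $T$ be a linear or antilinear operator of Hilbert--Schmidt norm $1$. By the inequality of arithmetic and geometric means, the product of its $k$ largest singular values is at most $k^{-k/2}$. Hence
\begin{align}\label{gain}
\vol(Tu_1,\dots,Tu_k)\leq k^{-k/2}\vol(u_1,\dots,u_k).
\end{align}

\begin{Definition}\label{Gamma}
Let $B\subseteq M\subseteq\mathbf B(\CH)$ be von Neumann algebras and let $\Omega\in\CH$ be a unit vector. For $k\geq1$, put
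\begin{align*}
\Gamma_k(B,M)=\sup\abs{\det[\langle\Omega,x_jy_l\Omega\rangle]_{j,l=1}^k}^{1/k},
\end{align*}
the supremum being over all contractions $x_1,\dots,x_k\in B$ and $y_1,\dots,y_k\in M'$.
\end{Definition}

A chain $G_1\subseteq\dots\subseteq G_m$ of type $\rm I$ factors on $\CH$ gives a factorization
\begin{align}\label{legs}
\CH=\CH_0\otimes\dots\otimes\CH_m,\qquad G_n=\mathbf B(\CH_0\otimes\dots\otimes\CH_{n-1})\otimes1.
\end{align}
We say that a unit vector \emph{factorizes} at a type $\rm I$ factor $G$ if its vector state is pure on $G$. For $G=G_n$, this means that it is the tensor product of a vector on the legs $0,\dots,n-1$ and a vector on the legs $n,\dots,m$. The next lemma multiplies the gain of Eq. \eqref{gain} along the legs.

\begin{Lemma}\label{alternating}
Let $G_1\subseteq\dots\subseteq G_m$ be type $\rm I$ factors on $\CH$. Let $\xi,\xi'$ be unit vectors such that $\xi$ factorizes at $G_n$ for every odd $n$, and $\xi'$ factorizes at $G_n$ for every even $n$. Then, for all contractions $x_1,\dots,x_k\in G_1$ and $y_1,\dots,y_k\in G_m'$,
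\begin{align*}
\abs{\det[\langle\xi',x_jy_l\xi\rangle]}\leq k^{-km/2}.
\end{align*}
\end{Lemma}

\begin{proof}
In the factorization of Eq. \eqref{legs}, we have
\begin{align*}
\xi=\xi_0\otimes\xi_{1,2}\otimes\xi_{3,4}\otimes\cdots,\qquad \xi'=\xi_{0,1}\otimes\xi_{2,3}\otimes\cdots,
\end{align*}
with unit vectors $\xi_0\in\CH_0$ and $\xi_{n-1,n}\in\CH_{n-1}\otimes\CH_n$, $1\leq n\leq m$. One of the two products ends with a unit vector $\xi_m\in\CH_m$: the first if $m$ is odd, the second if $m$ is even. Define antilinear operators $T_n:\CH_{n-1}\to\CH_n$ by
\begin{align*}
\langle v,T_nu\rangle=\langle u\otimes v,\xi_{n-1,n}\rangle.
\end{align*}
Each has Hilbert--Schmidt norm $1$. Put $T=T_m\cdots T_1$.

Let $x\in G_1=\mathbf B(\CH_0)$ and $y\in G_m'=\mathbf B(\CH_m)$. We evaluate $\langle\xi',xy\xi\rangle$ one leg at a time. Contracting the leg $0$ replaces $\xi_{0,1}$, on the left, by $T_1x\xi_0\in\CH_1$. Contracting the leg $1$ then replaces $\xi_{1,2}$, on the right, by $T_2T_1x\xi_0\in\CH_2$. After $m$ steps we obtain
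\begin{align*}
\langle\xi',xy\xi\rangle=\begin{cases}\langle Tx\xi_0,y\xi_m\rangle,& m\text{ odd},\\ \langle y^*\xi_m,Tx\xi_0\rangle,& m\text{ even}.\end{cases}
\end{align*}
In both cases Eq. \eqref{Hadamard} bounds the determinant by $\vol(Tx_1\xi_0,\dots,Tx_k\xi_0)$. Now apply Eq. \eqref{gain} $m$ times.
\end{proof}

For the rest of this section, let $L$ be a self-adjoint operator on $\CH$ with spectrum in $\{0,1,2,\dots\}$ and kernel $\C\Omega$, where $\norm\Omega=1$. Put $\alpha_t=\Ad e^{itL}$. Let $M_r$, $a\leq r\leq b$, be von Neumann algebras on $\CH$, where $0<b-a\leq 2\pi$, such that
\begin{align}\label{speed}
\alpha_t(M_r)\subseteq M_{r'}\quad\text{whenever } r+\abs t\leq r'.
\end{align}

\begin{Theorem}\label{decay}
Write $b-a=d+2\tau$ with $d,\tau>0$. Let $N\geq1$ and $r_n=a+\tau+nd/N$ for $0\leq n\leq N$. Suppose that $M_{r_{n-1}}\subseteq M_{r_n}$ is split for $1\leq n\leq N$. Then there is $C<\infty$ such that
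\begin{align*}
\Gamma_k(M_a,M_b)\leq Ck^{-\gamma}\ \text{ for all }k\geq1,\qquad\text{where }\ \gamma=\frac d{4\pi}\log\Big(1+\frac{N\tau}d\Big).
\end{align*}
\end{Theorem}

\begin{proof}
Choose type $\rm I$ factors $F_n$ with $M_{r_{n-1}}\subseteq F_n\subseteq M_{r_n}$. They form a chain, and the elementary tensors of the corresponding factorization are total in $\CH$. So there is a unit vector $\eta$ which factorizes at every $F_n$ and satisfies $\kappa=\langle\Omega,\eta\rangle\neq0$.

Let $E_n$ be the spectral projection of $L$ for the value $n$, and put $\eta_z=\sum_{n\geq0}z^nE_n\eta$ for $\abs z\leq1$. This function is continuous on the closed disc and holomorphic inside, with $\eta_0=\kappa\Omega$ and $\eta_{e^{it}}=e^{itL}\eta$. Fix contractions $x_1,\dots,x_k\in M_a$ and $y_1,\dots,y_k\in M_b'$, and define
\begin{align*}
D(z)=\det[\langle\eta_{\bar z},x_jy_l\eta_z\rangle]=\det[\langle x_j^*\eta_{\bar z},y_l\eta_z\rangle].
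\end{align*}
Then $D$ is continuous on the closed disc and holomorphic inside. By Eq. \eqref{Hadamard}, $\abs D\leq1$. At the center,
\begin{align}\label{center}
D(0)=\abs\kappa^{2k}\det[\langle\Omega,x_jy_l\Omega\rangle].
\end{align}

Let $\abs t\leq\tau$. By Eq. \eqref{speed}, all the factors $\alpha_{\pm t}(F_n)$ lie between $M_a$ and $M_b$. Put
\begin{align*}
q=1+\lceil2N\abs t/d\rceil\leq2+2N\abs t/d,\qquad m=\lceil N/q\rceil.
\end{align*}
If $n\geq1$ and $n+q\leq N$, then $r_n+2\abs t\leq r_{n+q-1}$. So $\alpha_{\pm2t}(F_n)\subseteq M_{r_{n+q-1}}\subseteq F_{n+q}$, that is,
\begin{align*}
\alpha_{\pm t}(F_n)\subseteq\alpha_{\mp t}(F_{n+q}).
\end{align*}
As $1+(m-1)q\leq N$, we obtain a chain of $m$ type $\rm I$ factors
\begin{align*}
\alpha_t(F_1)\subseteq\alpha_{-t}(F_{1+q})\subseteq\alpha_t(F_{1+2q})\subseteq\cdots.
\end{align*}
The vector $e^{itL}\eta$ factorizes at its odd members, and $e^{-itL}\eta$ factorizes at its even members. Lemma \ref{alternating} gives
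\begin{align*}
\log\abs{D(e^{it})}\leq-\frac m2\,k\log k\leq-\frac N{4(1+N\abs t/d)}\,k\log k,\qquad\abs t\leq\tau.
\end{align*}
On the rest of the circle $\log\abs D\leq0$. Since $\log\abs D$ is subharmonic,
\begin{align*}
\log\abs{D(0)}\leq-\frac{k\log k}{2\pi}\int_{-\tau}^\tau\frac{N\,dt}{4(1+N\abs t/d)}=-\gamma\,k\log k.
\end{align*}
By Eq. \eqref{center}, the theorem holds with $C=\abs\kappa^{-2}$.
\end{proof}

Note that $\gamma\to\infty$ as $N\to\infty$, with $d$ and $\tau$ fixed. The choice of the type $\rm I$ factors, over which we have no control, affects only the constant $C$.

\begin{Corollary}\label{rapid}
Suppose that $M_r\subseteq M_{r'}$ is split for all $r<r'$. Then $\Gamma_k(M_a,M_b)=O(k^{-\gamma})$ for every $\gamma>0$. If moreover $\Omega$ is cyclic and separating for $M_b$, with modular operator $\Delta_b$, then the map $\Phi:M_a\ni x\mapsto\Delta_b^{1/4}x\Omega$ is nuclear.
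\end{Corollary}

\begin{proof}
The first assertion is immediate from Thm. \ref{decay}. Let $J_b$ be the modular conjugation. Since
\begin{align*}
\langle\Phi(x),\Phi(\tilde x)\rangle=\langle\Omega,x^*J_b\tilde x^*J_b\Omega\rangle,
\end{align*}
we have $\vol(\Phi(x_1),\dots,\Phi(x_k))\leq\Gamma_k(M_a,M_b)^{k/2}$ for all contractions $x_j\in M_a$.

Let $\delta_k$ be the infimum of $\norm{(1-p)\Phi}$ over the orthogonal projections $p$ of rank less than $k$. Given $0<\delta<\delta_k$, we can choose contractions $x_1,\dots,x_k$ successively so that each $\Phi(x_j)$ has distance more than $\delta$ from the span of its predecessors. The volume then exceeds $\delta^k$. Thus $\delta_k\leq\Gamma_k(M_a,M_b)^{1/2}=O(k^{-2})$.

Choose projections $p_n$ of rank less than $2^n$ with $\norm{(1-p_n)\Phi}=O(4^{-n})$. Then $p_0=0$ and $\Phi=\sum_{n\geq0}(p_{n+1}-p_n)\Phi$. Expanded in an orthonormal basis of its range, the $n$-th term is a sum of at most $2^{n+2}$ rank one maps of norm $O(4^{-n})$. Hence $\Phi$ is nuclear.
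\end{proof}

\section{The multiplicities of $L_0$}\label{Multiplicities}

From now on $\CA$ is an arbitrary net. For $0<r<\pi$, let $M_r=\CA(I_{\tan(r/2)})$ be the algebra of the arc $\{e^{i\vartheta}:\abs\vartheta<r\}$. Eq. \eqref{speed} holds with $L=L_0$, so Cor. \ref{rapid} already shows that the split property implies modular nuclearity.

This is a statement about the unit balls of the local algebras. It would say little about $\dim Q_h$ if the vectors of $Q_h$ could be created from the vacuum only by local operators of enormous norm. Our first aim is to rule that out by means of locality. The split property is not assumed for this. Recall the constant $\rho_0$ of Prop. \ref{edge}.

\begin{Lemma}\label{analytic}
Let $\psi\in Q_h$ be a unit vector and let $y\in\CA(I_1')$ be a contraction. Then there is a function $f$, holomorphic near the disc $\abs\lambda\leq\rho_0$, such that
\begin{enumerate}
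\item $f(\lambda)=\langle V(\lambda)\psi,yV(\lambda)\psi\rangle$ for $0<\lambda\leq\rho_0$;
\item $f(0)=\omega(y)$;
\item $\abs{f(\lambda)}\leq2^{6h\abs\lambda/\rho_0}$ for $\abs\lambda\leq\rho_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Define holomorphic functions on $W_+$ and $W_-$, respectively, by
\begin{align*}
F_+(z,w)=\langle\psi(\bar z),y\,\psi(w)\rangle,\qquad F_-(z,w)=\langle\psi^\dagger(\bar w),y\,\psi^\dagger(z)\rangle.
\end{align*}
By Eq. \eqref{coherent}, both are bounded by $\abs{\im z}^{-h}\abs{\im w}^{-h}$. So their boundary values on $\R^2$ exist and are distributions of finite order.

Let $K_1,K_2\subseteq I_1$ be disjoint intervals and let $f_j\in C_c^\infty(K_j)$. Choose $a_n\in\CA(K_1)$ for $\bar f_1$ and $b_n\in\CA(K_2)$ for $f_2$ as in Lemma \ref{localization}. The operators $a_n^*$, $y$ and $b_n$ commute with one another. Therefore
\begin{align*}
\langle\psi[\bar f_1],y\,\psi[f_2]\rangle=\lim_n\omega(a_n^*yb_n)=\lim_n\omega(b_nya_n^*)=\langle\psi^\dagger[\bar f_2],y\,\psi^\dagger[f_1]\rangle.
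\end{align*}
This says that the two boundary values agree on $f_1\otimes f_2$. Hence, in $(-1,1)^2$, their difference is supported on the diagonal. Having finite order, it is annihilated there by $(z-w)^N$ for some $N$. Thus Prop. \ref{edge} applies to $(z-w)^NF_\pm$.

Restricting to $(z,w)=(-i\lambda,i\lambda)$, we find that
\begin{align*}
f(\lambda)=\lambda^{2h}F_\pm(-i\lambda,i\lambda),\qquad\pm\re\lambda>0,
\end{align*}
extends to a meromorphic function on $\abs\lambda<3\rho_0$ whose only possible pole is $0$. Property $(1)$ holds by the definition of $\psi(i\lambda)$. By Eq. \eqref{coherent},
\begin{align}\label{sector}
\abs{f(\lambda)}\leq\big(\abs\lambda/\abs{\re\lambda}\big)^{2h},\qquad\re\lambda\neq0.
\end{align}
In particular $\abs f\leq1$ on the real axis, so there is no pole.

For $(2)$, put $y_\lambda=V(\lambda)^*yV(\lambda)$. This operator commutes with $\CA(I_1)$ when $0<\lambda\leq1$. So, for $x,\tilde x\in\CA(I_1)$,
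\begin{align*}
\langle x\Omega,y_\lambda\tilde x\Omega\rangle=\langle\tilde x^*x\Omega,V(\lambda)^*y\Omega\rangle\longrightarrow\langle x\Omega,\tilde x\Omega\rangle\,\omega(y)\quad\text{as }\lambda\downarrow0.
\end{align*}
Since $\CA(I_1)\Omega$ is dense, $y_\lambda\to\omega(y)1$ weakly, and $f(0)=\omega(y)$.

For $(3)$, note that $\abs{1+\lambda^2/(4\rho_0^2)}=2\abs{\re\lambda}/\abs\lambda$ on the circle $\abs\lambda=2\rho_0$. By Eq. \eqref{sector} and the maximum principle, the function $(1+\lambda^2/(4\rho_0^2))^{2h}f(\lambda)$ is bounded by $4^h$ inside this circle. Hence
\begin{align*}
\abs{f(\lambda)}\leq4^h(4/3)^{2h}\leq2^{3h},\qquad\abs\lambda\leq\rho_0.
\end{align*}
In the upper and in the lower half of the disc $\abs\lambda<\rho_0$, the harmonic measure of the semicircle is
\begin{align*}
\frac2\pi\abs{\arg\frac{\rho_0+\lambda}{\rho_0-\lambda}}\leq\frac4\pi\arctan\frac{\abs\lambda}{\rho_0}\leq\frac{2\abs\lambda}{\rho_0}.
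\end{align*}
As $\abs f\leq1$ on the diameter, the two constants theorem gives $(3)$.
\end{proof}

Put $R_0=6/\rho_0$, an absolute constant, and
\begin{align*}
\mu(h,R)=\tfrac1{40}\,e^{-10hR_0/R}.
\end{align*}
We will extrapolate $f$ to $0$ from points that stay away from $0$. The resulting inequality between functionals is then converted into an overlap of vectors, as in Uhlmann's theory of transition probabilities \cite{Uh76}.

\begin{Proposition}\label{overlap}
Let $R\geq R_0$ and let $\psi\in Q_h$ be a unit vector. Then there is a contraction $x\in\CA(I_R)$ such that $\abs{\langle\psi,x\Omega\rangle}\geq\mu(h,R)$.
\end{Proposition}

\begin{proof}
Put $\rho=6/R\leq\rho_0$ and $m=\lceil6hR_0/R\rceil+1$, and consider the nodes
\begin{align*}
\lambda_j=\frac{(m+j)\rho}{6m}\in\Big[\frac\rho6,\frac\rho3\Big],\qquad0\leq j\leq m.
\end{align*}
The values at $0$ of their Lagrange polynomials are $c_j=\prod_{l\neq j}\frac{m+l}{l-j}$, and
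\begin{align}\label{Lagrange}
\sum_{j=0}^m\abs{c_j}\leq\sum_{j=0}^m\frac{(2m)^m}{j!\,(m-j)!}=\frac{(4m)^m}{m!}\leq(4e)^m\leq11^m.
\end{align}

Let $y\in\CA(I_1')$ with $0\leq y\leq1$, and let $f$ be as in Lemma \ref{analytic}. On the circle $\abs\zeta=\rho$ we have $\abs{f(\zeta)}\leq2^{6hR_0/R}\leq2^{m-1}$ and $\lambda_j/\abs{\lambda_j-\zeta}\leq1/2$. By the residue theorem,
\begin{align*}
\Big|f(0)-\sum_jc_jf(\lambda_j)\Big|=\bigg|\frac1{2\pi i}\oint_{\abs\zeta=\rho}\frac{f(\zeta)}\zeta\prod_{j=0}^m\frac{\lambda_j}{\lambda_j-\zeta}\,d\zeta\bigg|\leq\frac14.
\end{align*}
Put $\chi_j=\abs{c_j}^{1/2}V(\lambda_j)\psi$, and let $\varphi=\sum_j\langle\chi_j,\cdot\,\chi_j\rangle$. We regard $\varphi$ and $\omega$ as normal positive functionals on $\CA(I_1')$. Since $f(\lambda_j)\geq0$, we have shown that $\omega(y)\leq\frac14+\varphi(y)$ whenever $0\leq y\leq1$. Consequently,
\begin{align*}
\norm{\omega-\varphi}=\sup_{0\leq y\leq1}(\omega-\varphi)(2y-1)\leq\varphi(1)-\tfrac12.
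\end{align*}

Let $\xi$ be the vector representing $\varphi$ in the natural cone of $(\CA(I_1'),\Omega)$. The Powers--St\o rmer inequality states that $\norm{\Omega-\xi}^2\leq\norm{\omega-\varphi}$ (see \cite{Ha75}). Its left side equals $1+\varphi(1)-2\langle\xi,\Omega\rangle$. Hence $\langle\xi,\Omega\rangle\geq\frac34$.

The vectors $\oplus_j\chi_j$ and $\xi$ represent the same functional. So $\oplus_j\,y\chi_j\mapsto y\xi$, $y\in\CA(I_1')$, extends to a partial isometry $\CH^{m+1}\to\CH$ intertwining the actions of $\CA(I_1')$. Its entries are contractions $v_j\in\CA(I_1')'=\CA(I_1)$ with $\xi=\sum_jv_j\chi_j$. As $\lambda_j\geq1/R$, the contractions $x_j=V(\lambda_j)^*v_j^*V(\lambda_j)$ belong to $\CA(I_R)$, and
\begin{align*}
\frac34\leq\langle\xi,\Omega\rangle=\sum_j\abs{c_j}^{1/2}\langle\psi,x_j\Omega\rangle.
\end{align*}
By Eq. \eqref{Lagrange},
\begin{align*}
\sum_j\abs{c_j}^{1/2}\leq\big((m+1)11^m\big)^{1/2}\leq5^m\leq25\cdot5^{6hR_0/R}\leq25\,e^{10hR_0/R}.
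\end{align*}
Since $3/100>1/40$, one of the $x_j$ has the required property.
\end{proof}

\begin{Corollary}\label{dual}
Let $R\geq R_0$ and let $\psi_1,\dots,\psi_k\in Q_h$ be orthonormal. Then there are contractions $x_1,\dots,x_k\in\CA(I_R)$ with $\langle\psi_j,x_l\Omega\rangle=\mu(h,R)\,\delta_{jl}$.
\end{Corollary}

\begin{proof}
Let $p$ be the projection onto the span of the $\psi_j$. The set
\begin{align*}
\{px\Omega:x\in\CA(I_R),\ \norm x\leq1\}
\end{align*}
is a compact, convex and balanced subset of $p\CH$. By Prop. \ref{overlap}, its support function is at least $\mu(h,R)$ on the unit sphere of $p\CH$. By the separation theorem it contains the closed ball of radius $\mu(h,R)$, and hence the vectors $\mu(h,R)\psi_l$.
\end{proof}

\begin{Theorem}\label{growth}
Let $R>R_0$.
\begin{enumerate}
\item Suppose that $\Gamma_k(\CA(I_{R_0}),\CA(I_R))=O(k^{-\gamma})$ for some $\gamma>0$. Put $\theta=\frac2\pi\arctan\frac1{R+R_0}$. Then $\Tr e^{-sL_0}<\infty$ for all $s>22/(\gamma\theta)$.
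\item Suppose that $\Psi_{I_R,\beta}$ is nuclear for some $\beta>0$. Then $\Tr e^{-sL_0}<\infty$ for all $s>2\beta+20R_0/R$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Let $\psi_1,\dots,\psi_k$ be any finite orthonormal system in $Q_h$. By Eq. \eqref{character}, it is enough to bound $k$ in terms of $h$.

$(1)$. Take $x_1,\dots,x_k\in\CA(I_{R_0})$ from Cor. \ref{dual}, with $\mu=\mu(h,R_0)=e^{-10h}/40$. The function
\begin{align*}
D(w)=\det[\langle x_j\Omega,e^{iwP}x_l\Omega\rangle]
\end{align*}
is continuous for $\im w\geq0$ and holomorphic for $\im w>0$. It is bounded by $1$ because of Eq. \eqref{Hadamard}. If $w$ is real and $\abs w\geq R+R_0$, then $e^{iwP}x_le^{-iwP}\in\CA(I_R)'$ by locality. For such $w$ we get $\abs{D(w)}\leq(Ck^{-\gamma})^k$, with $C$ independent of $h$ and $k$. This set of $w$ has harmonic measure $\theta$ at the point $i$. So
\begin{align*}
\vol(e^{-P/2}x_1\Omega,\dots,e^{-P/2}x_k\Omega)^2=D(i)\leq(Ck^{-\gamma})^{k\theta}.
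\end{align*}
By Eq. \eqref{coherent}, $\psi_j=e^{-P/2}\psi_j(i/2)$ and $\norm{\psi_j(i/2)}=2^h$. Hence Eq. \eqref{Hadamard} gives
\begin{align*}
\mu^k=\det[\langle\psi_j(i/2),e^{-P/2}x_l\Omega\rangle]\leq2^{hk}D(i)^{1/2}.
\end{align*}
The two inequalities show that $\mu^24^{-h}\leq C^\theta k^{-\gamma\theta}$. Therefore $k^{\gamma\theta}\leq1600\,C^\theta e^{22h}$, which proves $(1)$.

$(2)$. Take $x_1,\dots,x_k\in\CA(I_R)$ from Cor. \ref{dual}. Write $\Psi_{I_R,\beta}=\sum_n\phi_n(\cdot)\xi_n$ with $\nu=\sum_n\norm{\phi_n}\norm{\xi_n}<\infty$. By the inequalities of Cauchy--Schwarz and Bessel,
\begin{align*}
k\,e^{-\beta h}\mu(h,R)=\sum_j\langle\psi_j,\Psi_{I_R,\beta}(x_j)\rangle\leq\sum_n\norm{\phi_n}\sum_j\abs{\langle\psi_j,\xi_n\rangle}\leq\nu\sqrt k.
\end{align*}
Thus $k\leq1600\,\nu^2e^{(2\beta+20R_0/R)h}$, which proves $(2)$.
\end{proof}

We treat first the case in which only one inclusion is known to be split. This is the distal split property considered in \cite{DLR01, BDL07}.

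\begin{Theorem}\label{distal}
For a local M\"obius covariant net $\CA$, the following statements are equivalent.
\begin{enumerate}
\item $\CA(I)\subseteq\CA(\tilde I)$ is split for some $I\Subset\tilde I$.
\item $\Tr e^{-sL_0}<\infty$ for some $s>0$.
\item $\Phi_{\tilde I,I}$ is nuclear for some $I\Subset\tilde I$.
\end{enumerate}
In particular, a single split inclusion forces all eigenspaces of $L_0$ to be finite dimensional.
\end{Theorem}

\begin{proof}
The implications $(2)\Rightarrow(3)\Rightarrow(1)$ are in Prop. \ref{known}.

$(1)\Rightarrow(2)$. Put $a=2\arctan R_0$, so that $M_a=\CA(I_{R_0})$. The given pair is conjugate to a pair of concentric intervals, which we may dilate. So $M_{a'}\subseteq M_{b'}$ is split for some $a<a'<b'<\pi$. Choose $0<\tau\leq a'-a$ with $b=b'+\tau<\pi$. Then $M_{a+\tau}\subseteq M_{b-\tau}$ is split. Thm. \ref{decay}, with $N=1$, gives $\Gamma_k(M_a,M_b)=O(k^{-\gamma})$ for some $\gamma>0$. Now apply Thm. \ref{growth}$(1)$ with $R=\tan(b/2)$.
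\end{proof}

We come to the main result.

\begin{Theorem}\label{main}
For a local M\"obius covariant net $\CA$, the following statements are equivalent.
\begin{enumerate}
\item $\CA$ has the split property.
\item $\Tr e^{-sL_0}<\infty$ for every $s>0$.
\item $T_{\tilde I,I}$ is a Hilbert--Schmidt operator for all $I\Subset\tilde I$.
\item $\CA$ satisfies $L^2$-nuclearity.
\item $\CA$ satisfies modular nuclearity.
\item $\CA$ satisfies Buchholz--Wichmann nuclearity.
\item $\CA$ satisfies conformal nuclearity.
\end{enumerate}
In particular, if two nets have unitarily equivalent representations of the M\"obius group and one of them has the split property, then so does the other.
\end{Theorem}

\begin{proof}
The inner distance takes all positive values, so $(2)\Leftrightarrow(3)\Leftrightarrow(4)$ by Prop. \ref{known}$(1)$. The other parts of that proposition give $(2)\Rightarrow(5)\Rightarrow(1)$ and $(2)\Rightarrow(6)\Rightarrow(7)$.

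$(1)\Rightarrow(2)$. Let $a=2\arctan R_0$ and $b=2\arctan(2R_0)$. By Cor. \ref{rapid},
\begin{align*}
\Gamma_k(\CA(I_{R_0}),\CA(I_{2R_0}))=O(k^{-\gamma})\quad\text{for every }\gamma>0.
\end{align*}
Apply Thm. \ref{growth}$(1)$ with $R=2R_0$. The number $\theta$ is fixed, so $22/(\gamma\theta)$ can be made arbitrarily small.

$(7)\Rightarrow(2)$. Apply Thm. \ref{growth}$(2)$ with $\beta\to0$ and $R\to\infty$.
\end{proof}

\begin{Remark}
\noindent
\begin{enumerate}
\item A diffeomorphism covariant net is split by \cite{MTW18}, so Thm. \ref{main} yields \cite[Thm. B]{HT26}. The split property is also part of the definition of complete rationality in \cite{KLM01}. Hence the vacuum character of every completely rational M\"obius covariant net converges.
\item The proof is quantitative. Let $\ell_0$ be the infimum of the inner distances at which the inclusions of $\CA$ are split, and let $s_0=\inf\{s>0:\Tr e^{-sL_0}<\infty\}$. Then $\ell_0\leq s_0$ by Prop. \ref{known}. In the other direction, take $a,b$ as in the last proof and $d=\tau=(b-a)/3$. The inclusions in Thm. \ref{decay} have inner distance at least $d/N$, since the derivative of $\log\tan(r/2)$ is at least $1$. So they are split whenever $N<d/\ell_0$. It follows that $s_0\leq C/\log(1/\ell_0)$ for all sufficiently small $\ell_0$, with an absolute constant $C$. We do not claim that this dependence is optimal.
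\item Cor. \ref{rapid} needs only a periodic dynamics of positive energy, with a unique ground state and the propagation bound of Eq. \eqref{speed}. It therefore also derives modular nuclearity from the split property for concentric double cones of a conformally covariant net on $\R\times S^n$, in any dimension, provided that the conformal Hamiltonian has integer spectrum. Periodicity is what places the vacuum at an interior point of the disc in the proof of Thm. \ref{decay}. We make no assertion about theories without it.
\end{enumerate}
\end{Remark}

\end{document}
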